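\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\R{\mathbb{R}}
\def\a{\alpha}
\def\ep{\varepsilon}
\def\H{\mathcal{H}^{N-2}}
\def\B{\mathcal{B}}
\def\P{\mathsf{P}}
\def\Id{\mathrm{Id}}
\def\wto{\rightharpoonup}
\def\res{\llcorner}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Singular limits in general domains]{Singular limits of a supercritical Neumann problem in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the behaviour, as $p\to+\infty$, of arbitrary solutions of
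\[
\begin{cases}
-\Delta u+u=u^p,\quad u>0 & \text{ in }\Omega,\\
\partial_\nu u=0 & \text{ on }\partial\Omega,
\end{cases}
\]
where $\Omega$ is any smooth bounded domain of $\R^N$, $N\ge3$. The solutions are uniformly bounded in $H^1$. Every limit consists of a potential and a varifold of codimension two, in equilibrium with each other. If the varifold vanishes, the potential obeys the reflection law of the radial multi-layer solutions. At the lowest energy level, of order $1/p$, the solutions concentrate on a rectifiable minimal set of codimension two, with energy density at least $8\pi e$ (half of this on the boundary).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and main results}
Let $\Omega$ be a smooth bounded domain of $\R^N$, $N\ge3$. Our subject is the asymptotic behaviour, as $p\to+\infty$, of the classical solutions of
\begin{equation}\label{main}
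\begin{cases}
-\Delta u+u=u^p & \text{ in }\Omega,\\
u>0 & \text{ in }\Omega,\\
\partial_\nu u=0 & \text{ on }\partial\Omega.
\end{cases}
\end{equation}

In a ball, this problem has many solutions beyond the critical exponent. Increasing radial solutions were found in \cite{BNW}, following \cite{ST}, and their limit as $p\to+\infty$ appears in \cite{GN}. Bonheure, Grossi, Noris and Terracini \cite{BGNT} then produced, for every $k$ and all large $p$, a radial solution with $k$ layers (see also \cite{BGT}). Its limit $U$ equals $1$ on $k$ spheres and solves $-\Delta U+U=0$ elsewhere. The radii form a critical point of the energy of $U$, which amounts to a \emph{reflection law}: on each sphere the two normal derivatives of $U$ are opposite. These works construct particular solutions. They leave open which limits are possible when neither the domain nor the solutions are symmetric.

In the plane much more is known. Starting with \cite{RW,AG}, it has been shown that positive solutions of the Dirichlet problem for $-\Delta u=u^p$ with $p\int|\nabla u|^2\le C$ concentrate at finitely many points, each of which carries the energy $8\pi e/p$ \cite{DIP,DGIP,Th}. Estimates uniform in $p$ were obtained in \cite{KS}, and solutions of \eqref{main} with interior and boundary peaks were built in \cite{MW}. For $N\ge3$, the existing blow-up theory concerns a fixed supercritical exponent \cite{Pa,WW,FWZ} or the Liouville equation \cite{DH,FWWW}, and it starts from a bound on the Dirichlet energy. To our knowledge there is no description of general solutions as $p\to+\infty$, nor an energy estimate uniform in $p$.

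We provide both, with no assumption of symmetry, energy or Morse index. We begin with the estimate.

\begin{theorem}\label{T1}
There exist $p_0$ and $C$, depending only on $\Omega$, such that every solution of \eqref{main} with $p\ge p_0$ satisfies
\[
\frac1{Cp}\le\int_\Omega u\le\|u\|_{H^1}^2\le C\int_\Omega u\le C|\Omega|.
\]
\end{theorem}

The main point is the third inequality, which says that $\int u^{p+1}\le C\int u^p$. An $L^\infty$ bound cannot be expected, since even radial solutions of the supercritical equation may converge to singular ones \cite{Mi}.

To describe the limits, call $X\in C^1(\overline\Omega;\R^N)$ \emph{admissible} if $X\cdot\nu=0$ on $\partial\Omega$. The first variation of $I(U)=\|U\|_{H^1}^2$ along the flow of $X$ is
\[
\delta I(U)[X]=\int_\Omega\Big((|\nabla U|^2+U^2)\dv X-2\,DX\,\nabla U\cdot\nabla U\Big)dx .
\]
An $(N-2)$-\emph{varifold} is a finite measure $V$ on the pairs $(x,S)$, where $x\in\overline\Omega$ and $S$ is the orthogonal projection onto an $(N-2)$-plane. Its weight $\|V\|$ is its marginal on $\overline\Omega$, and the first variation of its area is $\delta V[X]=\int S:DX\,dV$. We regard $\delta I(U)$ and $\delta V$ as functionals on admissible fields, and call $V$ \emph{stationary} if $\delta V=0$. This is the weak form of a minimal submanifold with free boundary on $\partial\Omega$.

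\begin{theorem}\label{T2}
Let $u_n$ solve \eqref{main} with $p=p_n\to+\infty$, and let $m_n=\int_\Omega u_n$. Along a subsequence, $m_n\to m$, $u_n\wto U$ in $H^1(\Omega)$, and
\[
\frac{u_n^{p_n}}{m_n}\,dx\wto\lambda,\qquad \frac{|\nabla(u_n-U)|^2}{m_n}\,dx\wto\|V\|,
\]
where $\lambda$ is a probability measure and $V$ is an $(N-2)$-varifold. Moreover:
\begin{itemize}
\item[(i)] $0\le U\le1$, $-\Delta U+U=m\lambda$ with Neumann conditions, and $\|V\|\ge(1-U)\lambda$;
\item[(ii)] if $m>0$, then $\delta I(U)+m\,\delta V=0$; if $m=0$, then $U=0$ and $V$ is nonzero and stationary;
\item[(iii)] if $V=0$, then $u_n\to U$ in $H^1(\Omega)$, and $U$ is the capacitary potential of $\{U=1\}$. It satisfies the reflection law wherever this set is a smooth hypersurface of $\Omega$.
\end{itemize}
\end{theorem}

Radial solutions always fall under (iii), see Remark \ref{rem:radial}. So the varifold is a phenomenon which the radial theory cannot see. At the lowest energy level allowed by Theorem \ref{T1} it is all that remains, and we can say much more about it. Let $G$ be the Neumann Green function of $-\Delta+1$ in $\Omega$.

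\begin{theorem}\label{T3}
Let $u_n$ be as above, with $p_n\int_\Omega u_n$ bounded. Along a subsequence, there are a nonempty compact $(N-2)$-rectifiable set $\Sigma\subset\overline\Omega$ of finite $\H$ measure and functions $\vartheta\le\Theta$ on $\Sigma$, bounded and bounded away from zero, such that:
\begin{itemize}
\item[(i)] $p_n|\nabla u_n|^2dx\wto\Theta\,\H\res\Sigma$ and $p_nu_n^{p_n}dx\wto\vartheta\,\H\res\Sigma$;
\item[(ii)] the rectifiable varifold carried by $\Sigma$ with multiplicity $\Theta$ is stationary;
\item[(iii)] $\Theta\ge8\pi e$ a.e.\ on $\Sigma\cap\Omega$, and $\Theta\ge4\pi e$ a.e.\ on $\Sigma\cap\partial\Omega$;
\item[(iv)] $\{u_n\ge1\}\to\Sigma$ in the Hausdorff distance, and
\[
p_nu_n\to\int_\Sigma G(\cdot,x)\,\vartheta(x)\,d\H(x)\quad\text{in }C^1_{loc}(\overline\Omega\setminus\Sigma).
\]
\end{itemize}
\end{theorem}

By Allard's regularity theorem \cite{A1}, a dense relatively open subset of $\Sigma\cap\Omega$ is a smooth minimal submanifold. Thus large exponents lead to minimal submanifolds of codimension two, as the Ginzburg--Landau equation \cite{BBO} and $p$-harmonic maps to the circle \cite{St} do, although here the unknown is a positive scalar function. The constant $4\pi e$ is attained (Remark \ref{rem:sharp}), and the order $1/p$ in Theorem \ref{T1} is therefore optimal.

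We do not prove that every equilibrium $(U,V)$ arises as a limit, nor that $\Theta$ is quantized. The regularity of the set $\{U=1\}$ is also left open (Conjecture \ref{conj}).

\subsection{Organization of the paper and main ideas}
Section \ref{S2} is about the limit problem. The Poho\v{z}aev identity alone would only give a generalized varifold in the sense of \cite{AS}. We obtain a true one from the positivity of the potential energy tensor of a positive mass, a classical object in gravitation \cite{Ch}.

In Section \ref{S3} we adapt Pacard's monotonicity formula \cite{Pa}, with constants independent of $p$. We deduce a regularity criterion with an asymptotically sharp threshold, by means of the doubling argument of \cite{PQS}.

Theorem \ref{T1} is proved in Section \ref{S4}. If the energy were much larger than the mass $\int u^p$, most of it would lie where $u$ is very large. By cone splitting, as in \cite{CN}, we find a ball in which it concentrates on a flat $(N-2)$-plane. Allard's strong constancy lemma \cite{A2} shows that most transversal $2$-planes carry the same energy. On many of these planes, however, $u$ is too small for this to happen.

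Theorem \ref{T2} follows in Section \ref{S5}, and Theorem \ref{T3} in Section \ref{S6}. For the constant $8\pi e$ we show that a well chosen transversal plane passes through a peak of the solution, and then use a planar capacity estimate. The choice of good slices by maximal functions comes from the theory of harmonic maps \cite{L,LR}.

\subsection{Notation}
\begin{itemize}
\item[-] $B_r$ is the ball of $\R^N$ with centre $0$ and radius $r$. We split $\xi\in\R^N$ as $(y,z)\in\R^{N-2}\times\R^2$.
\item[-] The exponent $p$ is always large, and $\a=2/(p-1)$. Constants $c,C$ do not depend on $p$ or on the solution. Along a sequence we often omit the index $n$.
\item[-] Functions in $H^1$ are taken quasi-continuous. For measures, $\wto$ denotes weak-$*$ convergence.
\end{itemize}

\tableofcontents

\section{The limit problem}\label{S2}

\subsection{The layer solutions of the limit problem}

\begin{definition}
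A function $U\in H^1(\Omega)$, with $0\le U\le1$ and $U\not\equiv0$, is a \emph{layer solution} if $\delta I(U)=0$ and $-\Delta U+U$, with Neumann conditions, is a nonnegative measure on $\overline\Omega$ carried by $K=\{U=1\}$.
\end{definition}

The limits found in \cite{BGNT} are of this kind, and so is the constant $1$.

\begin{proposition}\label{prop:layer}
A layer solution is the capacitary potential of $K$: it minimizes $I$ among the functions equal to $1$ quasi-everywhere on $K$. If, in a ball contained in $\Omega$, the set $K$ is a smooth hypersurface, then the two one-sided normal derivatives of $U$ are opposite there.
\end{proposition}

\begin{proof}
The measure $\sigma=-\Delta U+U$ does not charge sets of zero capacity. Hence $(U,v-U)_{H^1}=\int(v-U)\,d\sigma=0$ for every competitor $v$, which proves the first claim. On each side of the hypersurface, $U$ solves $-\Delta U+U=0$ with trace $1$, so it is smooth up to $K$. Let $\nu_K$ be the outer normal of the side $+$. For $X$ supported in the ball, an integration by parts gives
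\[
0=\delta I(U)[X]=\int_K\big(|\nabla U^-|^2-|\nabla U^+|^2\big)X\cdot\nu_K .
\]
Thus $|\nabla U^+|=|\nabla U^-|$, and the signs are determined by $U\le1$.
\end{proof}

By analogy with \cite{TT} we expect the following, which is not used below.

\begin{conjecture}\label{conj}
A nonconstant layer solution is locally Lipschitz, and $K\cap\Omega$ is a smooth hypersurface outside a closed set of dimension at most $N-2$.
\end{conjecture}

\subsection{The sign of the concentrated stress}
The next lemma says that positive sources cannot concentrate more than half of their energy in one direction.

\begin{lemma}\label{lem:sign}
Let $h_n\wto0$ in $H^1(\R^N)$ and $-\Delta h_n=\sigma_n-\sigma+g_n$, where $\sigma_n,\sigma\in H^{-1}$ are nonnegative measures and $g_n\to0$ in $H^{-1}$. Suppose that all the supports lie in a fixed compact set. Then, for every unit vector $a$,
\[
\liminf_{n\to\infty}\int\big(|\nabla h_n|^2-2(\partial_ah_n)^2\big)\ge0 .
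\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the Newtonian kernel and
\[
k(x)=-(a\cdot x)\,\partial_a\Phi(x)=(N-2)\Phi(x)\frac{(a\cdot x)^2}{|x|^2},\qquad k(0)=0.
\]
The function $k$ is nonnegative and lower semicontinuous. Since the Fourier transform of $\partial_a((a\cdot x)\Phi)$ is $2(a\cdot\xi)^2|\xi|^{-4}$, that of $k$ is $(|\xi|^2-2(a\cdot\xi)^2)|\xi|^{-4}$. As $N\ge3$, the quadratic form $q(f)=\langle k*f,f\rangle$ is continuous on the elements of $H^{-1}$ supported in a given compact set, and
\[
q(-\Delta h)=\int\big(|\nabla h|^2-2(\partial_ah)^2\big).
\]
For a nonnegative measure $\sigma\in H^{-1}$ we have $q(\sigma)=\iint k(x-x')\,d\sigma\,d\sigma$, by mollification and dominated convergence, because $k\le C\Phi$.

Now $\sigma_n\wto\sigma$ in $H^{-1}$, and hence as measures. Therefore $q(-\Delta h_n)=q(\sigma_n)-q(\sigma)+o(1)$, and $\liminf q(\sigma_n)\ge q(\sigma)$ by lower semicontinuity.
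\end{proof}

\section{Monotonicity of the rescaled energy}\label{S3}

\subsection{Reflection and rescaling}
Let $M$ be the closed manifold obtained by gluing two copies of $\overline\Omega$ along $\partial\Omega$, with the signed distance from $\partial\Omega$ as a coordinate. The Euclidean metric induces a Lipschitz metric $g$ on $M$, whose balls we denote by $\B_r(x)$. A solution of \eqref{main} extends evenly to a $C^{1,1}$ solution of $-\Delta_gu+u=u^p$ on $M$. Set
\[
\mu=(|\nabla u|_g^2+u^2)\,dv_g,\qquad \lambda_u=u^p\,dv_g,
\]
\[
E=\mu(M)=\int_Mu^{p+1},\qquad \Lambda=\lambda_u(M)=\int_Mu .
\]
H\"older's inequality, and the test function $\min\{u,t\}$, give
\begin{equation}\label{basic}
\Lambda\le|M|,\qquad \Lambda\le E,\qquad \mu(\{u<t\})\le t\Lambda\quad\text{for all }t>0 .
\end{equation}

For $x\in M$ let $\kappa_x$ be a chart of a fixed finite atlas, composed with an affine map so that $\kappa_x(0)=x$ and $g=\Id$ at $0$. We choose it in a Borel way with respect to $x$. All radii will be smaller than a small constant $r_0(\Omega)$. The function
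\[
w(\xi)=u_{x,r}(\xi):=r^\a u(\kappa_x(r\xi))
\]
solves
\begin{equation}\label{eq:w}
-\dv(A\nabla w)+r^2\gamma w=\gamma w^p,
\end{equation}
where $A$ and $\gamma$ are the values of $\sqrt{\det g}\,g^{-1}$ and $\sqrt{\det g}$ at $r\xi$. Thus $A(0)=\Id$, $\gamma(0)=1$ and $|\nabla A|+|\nabla\gamma|\le Cr$.

Multiplying \eqref{eq:w} by $\partial_aw$, with $|a|=1$, we obtain
\begin{equation}\label{stat}
\begin{gathered}
\partial_a|\nabla w|^2=2\dv(\partial_aw\,\nabla w)+\dv F+f,\\
|F|+|f|\le C\Big(\ep|\nabla w|^2+r^2w^2+\frac{w^{p+1}}p\Big),
\end{gathered}
\end{equation}
on any open set where $(A,\gamma)$ is $\ep$-close to $(\Id,1)$ in the Lipschitz norm, $\ep\le1$.

Let $\phi=c_N(1-|\xi|^2)_+^2$ and $\psi=4c_N(1-|\xi|^2)_+$, with $c_N$ such that $\int\psi=1$. Then $\nabla\phi=-\psi\,\xi$ and $\psi\le C\phi^{1/2}$. With $w=u_{x,r}$, we define the following functions of $(x,r)$:
\begin{gather*}
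D=\int(A\nabla w\cdot\nabla w+r^2\gamma w^2)\phi,\qquad \theta=\int\gamma w^p\phi,\qquad b=\int w\psi,\\
Q=D+\a b^2,\qquad J=\int(\xi\cdot\nabla w+\a w)^2\psi,\\
W=D-\frac2{p+1}\int\gamma w^{p+1}\phi+\a\int w^2\psi .
\end{gather*}
In terms of $u$,
\begin{equation}\label{scaling}
D=r^{2\a+2-N}\int\phi\Big(\frac{\kappa_x^{-1}}r\Big)d\mu,\qquad
\theta=r^{\a+2-N}\int\phi\Big(\frac{\kappa_x^{-1}}r\Big)d\lambda_u .
\end{equation}

\begin{lemma}\label{lem:basic}
For all $x$ and $r$ we have:
\begin{itemize}
\item[(i)] $b\le C$;
\item[(ii)] $-r\partial_rb=\theta-\a b+O(rD^{1/2})$;
\item[(iii)] $\int_{B_1}(w-b)^2\le CD$ and $\frac1p\int w^{p+1}\phi+|W-Q|\le Cp^{-1/2}Q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Test \eqref{eq:w} with $\zeta^4$, where $0\le\zeta\le1$ is a cut-off equal to $1$ on $B_1$. This gives $\int w^p\zeta^4\le C\int w\zeta^2\le C(\int w^p\zeta^4)^{1/p}$, and the claim follows.

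(ii) We have $r\partial_rw=\xi\cdot\nabla w+\a w$, so that $r\partial_rb=\a b-\int\nabla w\cdot\nabla\phi$. Testing \eqref{eq:w} with $\phi$ gives $\int\nabla w\cdot\nabla\phi=\theta+O(rD^{1/2})$.

(iii) The first estimate is the weighted Poincar\'e inequality \cite{BS}
\[
\int_{B_1}(w-b)^2\le C\int_{B_1}(1-|\xi|^2)^2|\nabla w|^2 .
\]
It implies $\int w^2\psi=b^2+O(D)$. Testing \eqref{eq:w} with $w\phi$, we find
\[
\int\gamma w^{p+1}\phi=D+\int wA\nabla w\cdot\nabla\phi\le C(D+bD^{1/2})\le Cp^{1/2}Q.\qedhere
\]
\end{proof}

\subsection{The monotonicity formula}

\begin{lemma}\label{lem:mono}
We have $r\partial_rW\ge J-CrQ(x,2r)$ and
\begin{equation}\label{mono}
W(x,r)\le W(x,\rho)+C\rho\,Q(x,2\rho)\qquad\text{for }r\le\rho .
\end{equation}
Moreover $Q\le CE$, and
\begin{equation}\label{comp}
Q(x',r')\le CQ(x,r)
\end{equation}
if $x'=x$ and $r'\le r$, or if $x'\in\overline{\B_{r/4}(x)}$ and $r'\le r/4$.
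\end{lemma}

\begin{proof}
Let $\dot w=r\partial_rw=\xi\cdot\nabla w+\a w$. By \eqref{eq:w}, tested with $\dot w\phi$, the variation of $w$ contributes to $r\partial_rW$ the term
\[
2\int\dot w\,(A\nabla w\cdot\xi+\a w)\psi\ge J-Cr^2\int_{B_1}|\nabla w|^2 .
\]
The variation of the factor $r^2$ gives a nonnegative term. That of $A$ and $\gamma$ gives $O(rQ)$, by Lemma \ref{lem:basic} (iii). This proves the differential inequality.

If $r'$ is also comparable to $r$, then \eqref{comp} follows by comparing the weights. Let $s=\sup_{t\le\rho}W(x,t)$, which is finite because $u\in C^1$. For $t\le\rho$ we have $Q(x,2t)\le C(s+Q(x,2\rho))$. Integrating the differential inequality, we get
\[
s\le W(x,\rho)+C\rho\,(s+Q(x,2\rho)).
\]
Since $r_0$ is small, this yields $s\le CQ(x,2\rho)$, and then \eqref{mono} and \eqref{comp}. Finally $Q(x,r_0)\le C(E+\Lambda^2)\le CE$ by \eqref{basic}.
\end{proof}

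To each point we associate the length
\[
\varrho(x)=2\,u(x)^{-(p-1)/2}.
\]

\begin{lemma}\label{lem:peak}
There are $\ep_p\to0$ and $c_0>0$ with the following properties. If $\varrho(x)\le r_0$, there is $x'\in\overline{\B_{\varrho(x)}(x)}$ such that
\begin{equation}\label{peak}
(1-\ep_p)\a\le Q(x',\rho)+C\rho\,Q(x',2\rho)\qquad\text{for all }\rho\in[\varrho(x),r_0].
\end{equation}
Moreover, for all $x$ and $r$,
\begin{equation}\label{epsreg}
pQ(x,r)<c_0\quad\Longrightarrow\quad \varrho(x)>r/8\quad\Longrightarrow\quad r^\a u(x)\le2 .
\end{equation}
\end{lemma}

\begin{proof}
If $\B_{\varrho(x)/2}(x)$ contains a point where $\varrho<\varrho(x)/2$, move to that point and repeat. The process stops, since $u$ is bounded. It ends at a point $x'$, at distance at most $\varrho(x)$ from $x$, such that $\varrho(x')\le\varrho(x)$ and $\varrho\ge\varrho(x')/2$ in $\B_{\varrho(x')/2}(x')$.

Let $\delta=\varrho(x')/4$. Then $w=u_{x',\delta}$ satisfies $w\le1$ in $B_1$ and $w(0)=2^{-\a}$. By \eqref{eq:w}, $|\nabla w|\le C$ in $B_{1/2}$. Hence
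\[
b(x',\delta/p)\ge p^{-\a}(2^{-\a}-C/p)=1-o(1),
\]
and \eqref{peak} follows from \eqref{mono} and Lemma \ref{lem:basic} (iii). If $\varrho(x)\le r/8$, then \eqref{peak} with $\rho=r/8$ and \eqref{comp} give $pQ(x,r)\ge c_0$. If $\varrho(x)>r/8$, then $r^\a u(x)\le16^\a\le2$.
\end{proof}

\begin{corollary}\label{cor:low}
Every solution satisfies $pE\ge c$.
\end{corollary}

\begin{proof}
If $pE$ is small, \eqref{epsreg} with $r=r_0$ gives $u^{p-1}\le C$. Then $u$ solves a linear equation with bounded coefficients, and $\max u\le C\Lambda\le CE<1$. This contradicts $\int u^p=\int u$.
\end{proof}

\section{Uniform bound of the energy}\label{S4}

\subsection{Proof of Theorem \ref{T1}}
We use two tools. If $\mu,\sigma$ are finite measures on $M$ and $s>0$, Vitali's covering lemma gives
\begin{equation}\label{vitali}
\mu\big(\{x:\ \sigma(\B_\rho(x))>s\,\mu(\B_{5\rho}(x))\text{ for some }\rho\}\big)\le\sigma(M)/s .
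\end{equation}
The second tool is a form of the strong constancy lemma \cite{A2}. Its short proof is postponed to Section \ref{sec:const}.

\begin{lemma}\label{lem:const}
Let $f_n\ge0$, $s_n$ and $S_n$ be scalar, vector and matrix valued functions in $L^\infty(\{|y|<3\})$, where $y\in\R^d$ and $d\ge1$. Suppose that
\[
\nabla f_n=\dv S_n+s_n,\qquad \|S_n\|_{L^1}+\|s_n\|_{L^1}\to0,\qquad f_n\,dy\wto c_*\,dy
\]
for a constant $c_*$. Then $f_n\to c_*$ in measure on $\{|y|<1\}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{basic} and Corollary \ref{cor:low}, only the inequality $E\le C\Lambda$ remains to be proved. Suppose that there is a sequence of solutions with
\[
p\to+\infty,\qquad H:=E/\Lambda\to+\infty .
\]

\underline{Step 1}. \emph{Choice of a point and of a scale.}
Let $L=(\log H)/(4\a)$, and consider the radii $r=\exp(-\ell)$ with $L/4\le\ell\le2L$. We have $E\le CH$ and, uniformly in this range,
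\begin{equation}\label{range}
p+\log(pH)=o(L),\qquad r^{-\a}\le H^{1/2},\qquad rp^2H\to0 .
\end{equation}
By Lemma \ref{lem:basic} (i) and (ii), for every $x\in M$ and every interval $\mathcal I$ in this range,
\begin{equation}\label{avg}
\Big|\int_{\mathcal I}(\theta-\a b)\,d\ell\Big|\le C .
\end{equation}

Let $Z$ be the set of the points $x$ such that $u(x)\ge H^{3/4}$ and
\[
\lambda_u(\B_\rho(x))\le H^{-3/4}\mu(\B_{5\rho}(x))\qquad\text{for all }\rho>0 .
\]
By \eqref{basic} and \eqref{vitali}, $\mu(M\setminus Z)\le2H^{3/4}\Lambda=o(E)$. For $x\in Z$ we have $r^\a u(x)\ge H^{1/4}$. So \eqref{epsreg} and \eqref{scaling} give
\begin{equation}\label{Z}
pQ(x,r)\ge c_0,\qquad \theta(x,r)\le CH^{-1/4}Q(x,20r).
\end{equation}
By Lemma \ref{lem:mono}, for a suitable constant $C_1$ the function $\widehat W=W+C_1rE$ satisfies $r\partial_r\widehat W\ge J\ge0$. By \eqref{range} and \eqref{Z}, $\widehat W=(1+o(1))Q$ on $Z$. Hence, for $x\in Z$, the oscillation of $\log\widehat W(x,\cdot)$ in our range is at most $\log(CpE)\le C\log(pH)$.

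Let $R=R_n\to+\infty$ slowly. For $\ell\in[L/2,L]$, let $Z_\ell$ be the set of the points $x\in Z$ such that
\begin{gather}
\widehat W(x,Rr)\le(1+1/R)\,\widehat W(x,r/R),\label{pinch}\\
pQ(x,r)>R\quad\text{or}\quad b(x,r)\le1/R.\label{small}
\end{gather}
Note that \eqref{small} implies $\a b^2\le CQ/R$.

Fix $x\in Z$. By the bound on the oscillation, \eqref{pinch} fails for a set of $\ell$ of measure at most $CR^2\log(pH)$. As for \eqref{small}, let $\ell_0$ be the first $\ell\in[L/2,L]$ at which $pQ\le R$, if there is one. By \eqref{comp} and \eqref{Z}, $p\theta\le CRH^{-1/4}$ on $[\ell_0+3,L]$. By \eqref{avg}, the integral of $b$ over this interval is at most $Cp+CRH^{-1/4}L$. So \eqref{small} fails for a set of $\ell$ of measure at most $3+CRp+CR^2H^{-1/4}L$. If $R$ grows slowly enough, both measures are $o(L)$, uniformly in $x\in Z$.

By \eqref{avg} we also have $\int_{L/2}^Lp\,\theta(x,20r)\,d\ell\le CL$ for every $x$. By Fubini's theorem we can fix $\ell\in[L/2,L]$, and thus $r$, such that
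\[
\mu(M\setminus Z_\ell)=o(E),\qquad \int_Mp\,\theta(x,20r)\,d\mu(x)\le CE .
\]
By Chebyshev's inequality and \eqref{vitali}, there is $x_n\in Z_\ell$ such that
\begin{equation}\label{centre}
p\,\theta(x_n,20r)\le C,\qquad
\mu(\B_\rho(x_n)\setminus Z_\ell)\le o(1)\,\mu(\B_{5\rho}(x_n))\quad\text{for all }\rho .
\end{equation}

\underline{Step 2}. \emph{The energy concentrates on a plane.}
Let
\[
w_n=u_{x_n,r},\qquad Q_n=Q(x_n,r),\qquad b_n=b(x_n,r),\qquad \theta_n=\int_{B_{10}}w_n^p .
\]
By \eqref{pinch}, $Q(x_n,tr)=(1+o(1))Q_n$ for every fixed $t>0$. From \eqref{Z} and \eqref{centre} we get
\begin{equation}\label{sizes}
pQ_n\ge c_0,\qquad p\theta_n\le C,\qquad \theta_n=o(Q_n).
\end{equation}
For every fixed $T$, Lemma \ref{lem:basic} (iii) gives $\int_{B_T}(w_n-b_n)^2\le C_TQ_n$. Together with \eqref{small} and $r^2\le\a$, it also gives
\begin{equation}\label{lower}
\int_{B_T}\Big((\a+r^2)w_n^2+\frac{w_n^{p+1}}p\Big)=o(Q_n).
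\end{equation}
Hence, along a subsequence, $Q_n^{-1}|\nabla w_n|^2d\xi\wto\mu_\infty$ in $\R^N$, with
\begin{equation}\label{cone}
\int\phi(\xi/t)\,d\mu_\infty=t^{N-2}\qquad\text{for all }t>0 .
\end{equation}

Let $\xi_0\in\spt\mu_\infty$. By \eqref{centre} there are $\xi_n\to\xi_0$ such that $x_n'=\kappa_{x_n}(r\xi_n)\in Z_\ell$. By \eqref{pinch} at $x_n'$ and \eqref{comp},
\[
\int_{r/R}^{Rr}J(x_n',t)\,\frac{dt}t\le\frac1R\,\widehat W(x_n',r)=o(Q_n).
\]
After rescaling by $r$, the transition map between $\kappa_{x_n}$ and $\kappa_{x_n'}$ is $C^1_{loc}$-close to an isometry. Using \eqref{lower}, we deduce that $\int_{B_T}((\xi-\xi_0)\cdot\nabla w_n)^2=o(Q_n)$ for every $T$. This applies in particular to $\xi_0=0$, which lies in $\spt\mu_\infty$ by \eqref{cone}. Let $\Pi$ be the linear span of $\spt\mu_\infty$. By subtraction,
\begin{equation}\label{tang}
\int_{B_T}(\partial_aw_n)^2=o(Q_n)\qquad\text{for all }a\in\Pi\text{ and }T>0 .
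\end{equation}
By \eqref{stat} and \eqref{lower}, $\mu_\infty$ is invariant under translations along $\Pi$. Since it is carried by $\Pi$, it is a multiple of the Lebesgue measure of $\Pi$, and \eqref{cone} forces $\dim\Pi=N-2$. After a rotation, $\Pi=\{z=0\}$ and $\mu_\infty=c_*\H\res\Pi$ with $c_*>0$.

\underline{Step 3}. \emph{An upper bound on good slices.}
Let $0\le\chi\le1$ be a cut-off supported in $\{|z|<1\}$, with $\chi(0)=1$, and set
\[
f_n(y)=\frac1{Q_n}\int|\nabla w_n(y,z)|^2\chi(z)\,dz .
\]
Multiply \eqref{stat}, for $a\in\Pi$, by $\chi/Q_n$ and integrate in $z$. By \eqref{lower} and \eqref{tang}, Lemma \ref{lem:const} applies, and $f_n\to c_*$ in measure on $\{|y|<1\}$. Write $\mathcal C_t(y)=\{(y',z):|y'-y|<t,\ |z|<3\}$. By the Hardy--Littlewood maximal theorem in $\R^{N-2}$, there is a set $Y_n\subset\{|y|<1\}$ with $|Y_n|\ge c$ such that, for $y\in Y_n$ and $t\le2$,
\[
f_n(y)\ge\frac{c_*}2,\quad
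\int_{\mathcal C_t(y)}(|\nabla w_n|^2+r^2w_n^2)\le CQ_nt^{N-2},\quad
\int_{\mathcal C_t(y)}w_n^p\le C\theta_nt^{N-2}.
\]

Fix $y\in Y_n$ and $|z|<1$, and let $x'=\kappa_{x_n}(r(y,z))$. For $t\le1$ we have
\[
D(x',tr)\le Ct^{2\a}Q_n,\qquad \theta(x',tr)\le Ct^\a\theta_n .
\]
By Lemma \ref{lem:basic} (ii),
\[
-t\frac d{dt}\big(t^{-\a}b(x',tr)\big)\le C\theta_n+CtrQ_n^{1/2}.
\]
Let $\tau=t^{-\a}$. Since $\theta_n\le C\a$ and $rQ_n^{1/2}\to0$, an integration gives $\tau\,b(x',tr)\le C(1+\log\tau)$. Therefore
\[
pQ(x',tr)\le C\tau^{-2}\big(pQ_n+(1+\log\tau)^2\big).
\]
Choose $t$ so that $\tau=\tau_n:=C_2(pQ_n)^{1/2}$. As $pQ_n\ge c_0$, if $C_2$ is large then $\tau_n\ge\max\{1,b_n\}$ and the right hand side is smaller than $c_0$. By \eqref{epsreg}, $w_n(y,z)\le2\tau_n$. Integrating over $Y_n$, we conclude that
\begin{equation}\label{much}
\int_{B_2\cap\{w_n\le2\tau_n\}}|\nabla w_n|^2\ge cQ_n .
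\end{equation}

\underline{Step 4}. \emph{Conclusion.}
Test \eqref{eq:w} with $\zeta\,(\min\{w_n,2\tau_n\}-b_n)$, where $\zeta$ is a cut-off supported in $B_3$ and equal to $1$ on $B_2$. This gives
\[
\int_{B_2\cap\{w_n\le2\tau_n\}}|\nabla w_n|^2\le C\tau_n\theta_n+C\int_{B_3}|\nabla w_n|\,|w_n-b_n|+Cr^2\int_{B_3}w_n^2 .
\]
By \eqref{sizes},
\[
\tau_n\theta_n/Q_n=C_2(p\theta_n)^{1/2}(\theta_n/Q_n)^{1/2}\to0 .
\]
The functions $(w_n-b_n)/Q_n^{1/2}$ are bounded in $H^1(B_3)$ and have zero mean with respect to $\psi$. Their gradients tend to $0$ in $L^2$ away from $\Pi$, so the functions tend to $0$ in $L^2(B_3)$. Hence the second term is $o(Q_n)$, and so is the third by \eqref{lower}. This contradicts \eqref{much}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:const}}\label{sec:const}
Let $\zeta$ be a cut-off supported in $\{|y|<2\}$ and equal to $1$ on $\{|y|<1\}$. Then $\nabla(\zeta f_n)=\dv(\zeta S_n)+\tilde s_n$, where the $\tilde s_n$ are supported in $\{|y|\le2\}$ and bounded in $L^1$. If $\Psi$ is the fundamental solution of $\Delta$ in $\R^d$,
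\[
\zeta f_n=\sum_{i,j}\partial_{ij}\Psi*(\zeta S_n^{ij})+\sum_i\partial_i\Psi*\tilde s_n^{\,i}.
\]
The first sum tends to $0$ in the sense of distributions. It also tends to $0$ in measure, by the weak $(1,1)$ estimate for singular integrals (which is trivial if $d=1$). The second sum is precompact in $L^1_{loc}$, because $\nabla\Psi\in L^1_{loc}$. It converges to $c_*\zeta$ in the sense of distributions, and hence in $L^1_{loc}$. \qed

\section{Behaviour of the solutions as $p\to+\infty$}\label{S5}

\begin{proof}[Proof of Theorem \ref{T2}]
\underline{Step 1}. \emph{Passage to the limit.}
By Theorem \ref{T1}, $u_n$ and $\tilde u_n=u_n/\sqrt{m_n}$ are bounded in $H^1(\Omega)$. Along a subsequence, $m_n\to m$, $u_n\wto U$, $\tilde u_n\wto\tilde U$ and $m_n^{-1}u_n^{p_n}dx\wto\lambda$. The measure $\lambda$ is a probability, since $\int u_n^{p_n}=m_n$. Clearly $U=\sqrt m\,\tilde U$. If $m=0$, then $\tilde U=0$, because $\int\tilde u_n=\sqrt{m_n}\to0$. In all cases
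\[
-\Delta\tilde U+\tilde U=\sqrt m\,\lambda
\]
with Neumann conditions. From $\int u_n^{p_n}\le|\Omega|$ we get $U\le1$.

Let $v_n=\tilde u_n-\tilde U$, which differs from $(u_n-U)/\sqrt{m_n}$ by $o(1)$ in $H^1$. We may assume that
\[
|\nabla v_n|^2dx\wto\omega,\qquad \big(|\nabla v_n|^2\,\Id-2\nabla v_n\otimes\nabla v_n\big)dx\wto\P\,\omega .
\]
The symmetric matrix $\P(x)$ satisfies $\P\le\Id$ and $\operatorname{tr}\P=N-2$.

Let $X$ be admissible. Multiplying the equation by $X\cdot\nabla u_n$, we get
\[
\delta I(\tilde u_n)[X]=\frac2{(p_n+1)m_n}\int_\Omega u_n^{p_n+1}\dv X,
\]
which tends to $0$ by Theorem \ref{T1}. Hence
\begin{equation}\label{balance}
\delta I(\tilde U)[X]+\int\P:DX\,d\omega=0 .
\end{equation}

\underline{Step 2}. \emph{The varifold.}
We claim that $\P\ge0$ almost everywhere with respect to $\omega$. Let $0\le\zeta\in C_c^\infty(\Omega)$. Lemma \ref{lem:sign} applies to
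\[
h_n=\zeta v_n,\qquad \sigma_n=\zeta u_n^{p_n}/\sqrt{m_n},\qquad \sigma=\sqrt m\,\zeta\lambda,
\]
because the remaining terms of $-\Delta h_n$ tend to $0$ weakly in $L^2$. It gives $\int\zeta^2\,\P a\cdot a\,d\omega\ge0$ for every $a$, which proves the claim in $\Omega$.

On the boundary, use in \eqref{balance} the field $X=\ep\chi(d/\ep)Y$. Here $d$ is the distance from $\partial\Omega$, $Y$ is any smooth field, and $\chi\in C_c^\infty(\R)$ satisfies $\chi(0)=0$ and $\chi'(0)=1$. As $\ep\to0$, $DX$ is bounded and converges pointwise to $-\mathbf 1_{\partial\Omega}\,Y\otimes\nu$. Therefore
\begin{equation}\label{bdry}
\P\nu=0\qquad\omega\text{-a.e.\ on }\partial\Omega .
\end{equation}
There, the nonnegative matrix $\Id-\P$ has trace $2$ and an eigenvalue equal to $1$. So all its eigenvalues are at most $1$, and the claim is proved.

The set of symmetric matrices with $0\le\P\le\Id$ and trace $N-2$ is the convex hull of the orthogonal projections of rank $N-2$. By a measurable selection, there is a varifold $V$ with $\|V\|=\omega$ whose barycentre at $x$ is $\P(x)$. Then \eqref{balance} reads $\delta I(\tilde U)+\delta V=0$.

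\underline{Step 3}. \emph{Comparison of the measures.}
Let $0\le\zeta\in C^1(\overline\Omega)$. Testing the equations of $u_n$ and $\tilde U$ with $\zeta u_n$ and $\zeta\tilde U$ respectively, we find
\begin{equation}\label{split}
\lim_{n\to\infty}\frac1{m_n}\int_\Omega\zeta u_n^{p_n+1}=\int\zeta U\,d\lambda+\int\zeta\,d\omega .
\end{equation}
For $0<\ep<1$ we have $u^{p+1}\ge(1-\ep)u^p-(1-\ep)^p$, and $(1-\ep)^{p_n}/m_n\to0$ by Theorem \ref{T1}. So the limit in \eqref{split} is at least $\int\zeta\,d\lambda$, that is, $\omega\ge(1-U)\lambda$. This completes the proof of (i) and (ii).

If $V=0$, then $u_n\to U$ strongly and $U=1$ almost everywhere with respect to $\lambda$. In particular $m>0$ and $U$ is a layer solution, so (iii) follows from Proposition \ref{prop:layer}.
\end{proof}

\begin{remark}\label{rem:radial}
If $\Omega$ is a ball and the $u_n$ are radial, then $V=0$. Indeed $u_n\to U$ locally uniformly away from the centre, so $\omega$ vanishes there by \eqref{split}. The bound $Q\le CE\le C\Lambda$ shows that $\omega$ has no atoms.
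\end{remark}

\section{Concentration in codimension two}\label{S6}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorem \ref{T1} we may assume that $p_nm_n\to\bar m>0$, and we have $Q\le C/p$ at all points and scales. Theorem \ref{T2} applies with $m=0$. It gives
\[
p_n|\nabla u_n|^2dx\wto\mu_*:=\bar m\|V\|,\qquad p_nu_n^{p_n}dx\wto\lambda_*:=\bar m\lambda\le\mu_*,
\]
and its proof shows that $p_n\int u_n^2\to0$. Let $\Sigma=\spt\mu_*$. We denote by $\tilde\mu$ the limit of $p\mu$ on $M$, and by $\tilde\Sigma$ its support. Thus $\tilde\mu$ is the sum of $\mu_*$ and its mirror image, so that the part of $\mu_*$ on $\partial\Omega$ is counted twice.

\underline{Step 1}. \emph{The concentration set.}
For fixed $x$ and $r$ we have $pb^2\to0$. Hence $pQ(x,r)$ and $pW(x,r)$ converge to
\[
D_*(x,r)=r^{2-N}\int\phi(\kappa_x^{-1}/r)\,d\tilde\mu\le C .
\]
By \eqref{mono}, $D_*(x,r)\le D_*(x,\rho)+C\rho$ for $r\le\rho$. So $D_*(x,0^+)$ exists.

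Suppose that $u_n^{p_n-1}$ is bounded near $x$ along a subsequence. Linear elliptic estimates then bound $u_n/m_n$ in $W^{2,q}$ near $x$, for all $q<\infty$. As $p_nm_n^2\to0$, it follows that $x\notin\tilde\Sigma$. Thus
\begin{equation}\label{high}
\inf_{\B_\rho(x)}\varrho\to0\qquad\text{for all }x\in\tilde\Sigma\text{ and }\rho>0 .
\end{equation}
On the other hand, if $D_*(x,r)$ is smaller than a suitable $c_1>0$ for some $r$, then $u_n^{p_n-1}$ is bounded near $x$, by \eqref{comp} and \eqref{epsreg}. Consequently
\begin{equation}\label{ahlfors}
c_1\le D_*(x,r)\le C\qquad\text{for }x\in\tilde\Sigma,
\end{equation}
and $p_nu_n$ is bounded in $W^{2,q}_{loc}(M\setminus\tilde\Sigma)$. Since $p_nu_n$ converges in $L^1(\Omega)$ to the Green potential of $\lambda_*$, statement (iv) will follow from (i) and \eqref{high}.

\underline{Step 2}. \emph{Rectifiability.}
Let $x\in\tilde\Sigma$, and let $\mu_0$ be a limit, as $r\to0$, of the measures $r^{2-N}(\kappa_x^{-1}/r)_\#\tilde\mu$. Then
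\[
c_N\int(t^2-|\xi|^2)_+^2\,d\mu_0=D_*(x,0^+)\,t^{N+2}\qquad\text{for all }t>0 .
\]
Differentiating twice with respect to $t^2$, we see that $\mu_0(B_t)/t^{N-2}$ is a dimensional multiple of $D_*(x,0^+)$. Hence $\tilde\mu$ has an $(N-2)$-density at $x$, which by \eqref{ahlfors} lies between two positive constants. The same holds for $\mu_*$ in $\R^N$, with half the value at boundary points.

By Preiss' theorem \cite{Pr}, a Radon measure whose $k$-density exists and is positive and finite almost everywhere is $k$-rectifiable. Therefore $\Sigma$ is rectifiable, it has finite measure, and $\mu_*=\Theta\H\res\Sigma$, where $\Theta$ is the density. Since $\lambda_*\le\mu_*$, we obtain (i) with $\vartheta\le\Theta$.

At almost every $x\in\Sigma$ there is an approximate tangent plane $\Pi$, and $\P$ and $\vartheta$ are approximately continuous. If $x\in\partial\Omega$, we may also assume that $\Pi\perp\nu(x)$ and that \eqref{bdry} holds at $x$. Fix such a point. Let $a\perp\Pi$, with $a\perp\nu(x)$ if $x\in\partial\Omega$, and let $X$ be admissible with $X(x)=a$. Test $\delta V=0$ with $\zeta((\cdot-x)/r)X$ and let $r\to0$. We get
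\[
\int_\Pi\P(x)a\cdot\nabla\zeta\,d\H=0\qquad\text{for all }\zeta\in C_c^\infty(\R^N).
\]
So $\P(x)a\in\Pi$ and $\P(x)a\cdot a=0$. Since $0\le\P\le\Id$ and $\operatorname{tr}\P=N-2$, it follows that $\P(x)$ is the projection onto $\Pi$. This proves (ii). It also shows that the limit of $p_n\nabla u_n\otimes\nabla u_n$, which is $\frac12(\Id-\P)\mu_*$, has no tangential part.

\underline{Step 3}. \emph{Blow-up and choice of a slice.}
Let $x$ be as above. Set $(\tilde\Theta,\tilde\vartheta)=(\Theta(x),\vartheta(x))$ if $x\in\Omega$, and twice this pair if $x\in\partial\Omega$. It remains to prove that $\tilde\Theta\ge8\pi e$ and $\tilde\vartheta\ge c$.

Choose coordinates in which $\Pi=\{z=0\}$. By \eqref{ahlfors}, the rescalings of $\tilde\Sigma$ at $x$ converge locally to $\Pi$ in the Hausdorff distance. By Steps 1 and 2 and a diagonal argument, there are $r_n\to0$ with $r_n^\a\to1$ such that $w_n=u_{x,r_n}$ has the following properties:
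\begin{itemize}
\item[(a)] $p|\nabla w_n|^2d\xi\wto\tilde\Theta\,\H\res\Pi$ and $p\,w_n^pd\xi\wto\tilde\vartheta\,\H\res\Pi$;
\item[(b)] $p\int_{B_{10}}(|\nabla_yw_n|^2+r_n^2w_n^2)\to0$;
\item[(c)] $w_n\to0$ in $L^1(B_{10})$ and locally uniformly in $B_{10}\setminus\Pi$;
\item[(d)] for some $\ep_n\to0$, every point of $\Pi\cap B_5$ lies within distance $\ep_n$ of a point where $\varrho_n:=2w_n^{-(p-1)/2}\le\ep_n$.
\end{itemize}

Fix $\eta\in(0,1]$. By (a) and Chebyshev's inequality, for large $n$ the inequality
\begin{equation}\label{slice}
p\int_{|z|<1}|\nabla w_n(y,z)|^2dz\le(1+\eta)\tilde\Theta
\end{equation}
holds on a fraction at least $\eta/3$ of $\{|y|<1\}$. By the maximal theorem we can choose a point $y_n$ in this set such that, for all $t\le2$,
\begin{gather}
p\int_{\mathcal C_t(y_n)}(|\nabla_yw_n|^2+r_n^2w_n^2)\le o(1)\,t^{N-2},\label{max1}\\
p\int_{\mathcal C_t(y_n)}w_n^p\le\frac C\eta\,(\tilde\vartheta+o(1))\,t^{N-2}.\label{max2}
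\end{gather}

\underline{Step 4}. \emph{The slice passes through a peak.}
Let $t_n>0$ be the minimum of
\[
\max\{|y-y_n|,\ \varrho_n(y,z)\}\qquad\text{over }|y-y_n|\le1,\ |z|\le1,
\]
and let $z_n$ be the second component of a minimum point. By (d), $t_n\to0$, and then $z_n\to0$ by (c). Consider
\[
v_n(\xi)=t_n^\a w_n\big((y_n,z_n)+t_n\xi\big).
\]
It solves an equation of the form \eqref{eq:w}, with $r=t_nr_n$ and with coefficients converging to $(\Id,1)$ in $C^{0,1}_{loc}$. By the definition of $t_n$:
\begin{itemize}
\item[-] $v_n^{p-1}\le4$ on each compact subset of the slab $\mathcal S=\{|y|<1\}$, for large $n$;
\item[-] $v_n\ge1$ at some point of $\overline{B_1}$.
\end{itemize}
Using $Q\le C/p$, Lemma \ref{lem:basic} and \eqref{max1}, we have for every $T$
\[
\int_{B_T}\big(v_n+p|\nabla v_n|^2\big)\le C_T,\qquad
p\int_{B_T}\Big(|\nabla_yv_n|^2+(t_nr_n)^2v_n^2+\frac{v_n^{p+1}}p\Big)\to0 .
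\]
Along a subsequence, $v_n$ converges in $L^2_{loc}$ to a constant $\beta$, and $p|\nabla v_n|^2d\xi\wto\mu_1$. By \eqref{stat}, $\mu_1$ is invariant under translations in $y$. By elliptic estimates, $v_n\to\beta$ locally uniformly in $\mathcal S$, and so $\beta\le1$.

We claim that $\beta=1$. Suppose that $\beta<1$. On compact subsets of $\mathcal S$, the function $v_n^p$ is exponentially small. Moreover $\sqrt p\,t_nr_nv_n\to0$ uniformly there, by the local $L^2$--$L^\infty$ estimate. So the equation shows that $\sqrt p\,\nabla v_n$ is locally bounded in $\mathcal S$. Hence $\mu_1$ has a locally bounded density in $\mathcal S$ and, by invariance, in all of $\R^N$.

On the other hand $\sup_{B_2}v_n^{p-1}\to+\infty$. Otherwise a subsequence would converge to $\beta$ uniformly in $\overline{B_1}$, where $v_n$ takes a value at least $1$. Apply Lemma \ref{lem:peak} at the points of $M$ corresponding to the maximum points of $v_n$ in $\overline{B_2}$, which we may assume to converge to some $\xi_*$. Use \eqref{peak} with the radius $\rho\,t_nr_n$, where $\rho>0$ is fixed, and multiply by $p$. Since $p\a\to2$, in the limit we get
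\[
2\le\rho^{2-N}\int\phi\Big(\frac{\xi-\xi_*}\rho\Big)d\mu_1+2\beta^2 .
\]
As $\rho\to0$ the first term on the right vanishes, and we obtain $\beta\ge1$. This contradiction proves the claim.

\underline{Step 5}. \emph{The bounds on the densities.}
By Step 4, $w_n(y_n,\cdot)\ge(1-o(1))t_n^{-\a}$ on the disc $\{|z-z_n|\le t_n\}$. By (c), $w_n(y_n,\cdot)=o(1)$ on $\{|z|=1\}$. The capacity of that disc relative to the unit disc is at least $2\pi/\log(2/t_n)$. Setting $s_n=\a\log(2/t_n)>0$, we infer from \eqref{slice} that
\[
(1+\eta)\tilde\Theta\ge(1-o(1))\frac{2\pi p\,t_n^{-2\a}}{\log(2/t_n)}=(1-o(1))\,4\pi\,\frac{e^{2s_n}}{s_n}.
\]
The minimum of $e^{2s}/s$ over $s>0$ is $2e$. Letting $\eta\to0$, we obtain $\tilde\Theta\ge8\pi e$.

Finally take $\eta=1$, and let $x_n=\kappa_x(r_n(y_n,z_n))$. We have $b(x_n,r_n)\to0$ by (c), and $b(x_n,t_nr_n)\to1$ by Step 4. By \eqref{max2}, $\theta(x_n,tr_n)\le Ct^\a(\tilde\vartheta+o(1))/p$ for $t\le1$. Integrating Lemma \ref{lem:basic} (ii) between the radii $t_nr_n$ and $r_n$, as in Step 3 of the proof of Theorem \ref{T1}, we get
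\[
(1-o(1))\,e^{s_n}\le o(1)+C(\tilde\vartheta+o(1))\,s_n .
\]
Since $e^s\ge\max\{1,s\}$, this gives $\tilde\vartheta\ge c$, and the proof is complete.
\end{proof}

\begin{remark}\label{rem:sharp}
The constant $4\pi e$ cannot be improved. Let $\Omega$ be invariant under $O(N-1)$, with $\overline\Omega$ disjoint from the axis. Let $\mathcal O$ be an orbit of least area in $\overline\Omega$; it lies on $\partial\Omega$. Invariant functions of $H^1(\Omega)$ embed compactly into every $L^q$, $q<\infty$. Hence $\|v\|_{H^1}^2/\|v\|_{p+1}^2$ has a minimum $S_p$ among them, which yields a solution $u_p$ with $\|u_p\|_{H^1}^2=S_p^{(p+1)/(p-1)}$. As in \cite{RW}, the test function
\[
v=\min\Big\{1,\ \frac4p\log^+\frac1{\operatorname{dist}(\cdot,\mathcal O)}\Big\}
\]
satisfies $p\|v\|_{H^1}^2\to4\pi\H(\mathcal O)$ and $\liminf\|v\|_{p+1}^2\ge1/e$. So
\[
\limsup_{p\to+\infty}p\|u_p\|_{H^1}^2\le4\pi e\,\H(\mathcal O).
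\]
The set $\Sigma$ of Theorem \ref{T3} is nonempty and invariant, so it contains an orbit. By (iii) it is a single orbit of least area, and $\Theta=4\pi e$ on it.
\end{remark}

\end{document}
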